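\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sd}{\mathsf d}
\newcommand{\ve}{\varepsilon}
\newcommand{\ou}{\overline u}
\newcommand{\uu}{\underline u}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{The David--Semmes problem in Carnot groups}
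\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be an $m$-regular measure on a Carnot group. We prove that if the $m$-dimensional quasi-Riesz transform is bounded on $L^2(\mu)$ then, outside a Carleson set of locations and scales, $\mu$ is close to a translated Haar measure of a homogeneous subgroup. This holds for all $m$ for the Kor\'anyi norm on the Heisenberg groups and for an explicit smooth gauge on any Carnot group. For $m\le2$ it holds for every gauge. In particular, when $m=1$ the support of $\mu$ is contained in a regular curve.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the geometric information carried by a single singular integral operator (SIO) on a Carnot group $\G=V_1\oplus\dots\oplus V_s$. Given a homogeneous gauge $N$ and a number $m>0$, the operator is the \emph{quasi-Riesz transform}
\begin{equation}\label{kernel}
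R_\mu f(x)=\int K(x^{-1}y)f(y)\,d\mu(y),\qquad
K(p)=\Big(\frac{p_1}{N(p)^{m+1}},\dots,\frac{p_s}{N(p)^{m+s}}\Big),
\end{equation}
where $\mu$ is an $m$-regular measure. Precise definitions are collected in Section~\ref{sec-prelim}.

For the Euclidean norm on $\R^n$, \eqref{kernel} is the $m$-dimensional Riesz transform. David and Semmes \cite{DS1,DS2} proved that $\mu$ is uniformly rectifiable if all SIOs with smooth odd kernels are bounded on $L^2(\mu)$, and they asked whether the Riesz transform alone suffices. This was confirmed for $m=1$ by Mattila, Melnikov and Verdera \cite{MMV}, for $m=n-1$ by Nazarov, Tolsa and Volberg \cite{NTV}, and for the remaining integers in the recent preprint \cite{OAI}. Non-integer dimensions were excluded by Vihtil\"a \cite{Vih}.

In Carnot groups most of the work has gone in the opposite direction, from geometry to boundedness. Chousionis, Li and Zimmerman \cite{CLZ} introduced the kernel \eqref{kernel} with $m=1$ in arbitrary Carnot groups and showed that it is bounded on $C^{1,\alpha}$ regular curves. F\"assler and Orponen \cite{FO} proved boundedness on all regular curves in the first Heisenberg group $\He^1$. Among the converse results, Hoffman and Jaye \cite{HJ} obtained Heisenberg analogues of the David--Semmes theorem, assuming that a whole class of SIOs is bounded. In $\He^1$, certain nonnegative kernels are known to force a $1$-regular set into a regular curve \cite{ChoLi,CLZh}; see also \cite{Zhang}. For the quasi-Riesz transform itself, the closest result is due to Chousionis and Mattila \cite{ChoMat}, who introduced the operator in $\He^n$. They showed that boundedness forces $m$ to be an integer, and that at almost every point the support is approximated by homogeneous subgroups along \emph{some} sequence of scales. Even in the plane, this conclusion is compatible with pure unrectifiability.

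We obtain such an approximation at \emph{all} small scales, with a Carleson estimate. Let $\mu_{x,r}(A)=r^{-m}\mu(x\,\delta_rA)$. Call a measure \emph{flat} if it is a Haar measure of a homogeneous subgroup of homogeneous dimension $m$. Put
$$
\alpha_\mu(x,r)=\inf_{\nu\text{ flat}}\ \sup\Big\{\Big|\int\varphi\,d\mu_{x,r}-\int\varphi\,d\nu\Big|:\ \operatorname{Lip}(\varphi)\le1,\ \supp\varphi\subset B(0,1)\Big\}.
$$

\begin{theorem}\label{main}
Let $\mu$ be an $m$-regular measure with support $E$ in a Carnot group $\G$, and suppose that $R_\mu$ is bounded on $L^2(\mu)$. Then $m$ is an integer. Suppose moreover that one of the following holds:
\begin{itemize}
\item[(a)] $m\le2$ or $\G=\R^n$, and $N$ is any gauge;
\item[(b)] $\G=\He^n$ and $N$ is the Kor\'anyi norm;
\item[(c)] $\G$ is arbitrary and $N$ is the smooth gauge $N_\lambda$ in \eqref{gauge}, with $0<\lambda\le\lambda(\G)$.
\end{itemize}
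Then for every $\ve>0$ there is a constant $C(\ve)$ such that
\begin{equation}\label{carleson}
\int_0^R\mu\big(\{y\in E\cap B(x,R):\alpha_\mu(y,r)>\ve\}\big)\,\frac{dr}r\le C(\ve)R^m
\end{equation}
for all $x\in E$ and $0<R\le\diam E$. The constant depends on $\mu$ only through its regularity constant and the norm of $R_\mu$.
\end{theorem}

In $\R^n$, condition \eqref{carleson} is one of the equivalent definitions of uniform rectifiability \cite[Theorem 1.2]{Tol}. Thus Theorem~\ref{main} contains the Euclidean results quoted above, which we do not use. It also has the following consequences.

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{main}:
\begin{enumerate}
\item At $\mu$-almost every point, every tangent measure of $\mu$ is flat.
\item If $m=1$, then $E$ is contained in a regular curve, that is, a closed connected $1$-regular set.
\item If $m$ is one less than the homogeneous dimension of $\G$, then $\mu$-almost all of $E$ is covered by countably many intrinsic $C^1$ hypersurfaces.
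\end{enumerate}
\end{corollary}

Part (2) extends the theorem of Mattila, Melnikov and Verdera to every Carnot group and every gauge. Combined with \cite{FO}, it shows that the Kor\'anyi quasi-Riesz transform is bounded on a $1$-regular subset of $\He^1$ if and only if the set lies in a regular curve.

Conditions (a)--(c) are used only to verify one linear property of the kernel, which we call nondegeneracy (Definition~\ref{nondeg}). We do not know whether every gauge has it. In general dimensions we claim neither that the tangent subgroups are unique nor that \eqref{carleson} implies boundedness.

The proof studies the reflectionless measures, in the sense of Jaye and Nazarov \cite{JN}, that arise as limits of the measures $\mu_{x,r}$. In the spirit of Preiss \cite{Pre}, one would like to show that such a measure is flat if it is almost flat at all large scales. (Rigidity of Euclidean reflectionless measures is studied in \cite{CLL}.) There is a new obstacle in Carnot groups. A height function in the $i$-th layer solves a nonlocal equation of order $i$. For $i\ge2$, cutoff functions can have infinite energy, and a height that grows linearly along a lower layer is invisible at large scales but dominant at small ones.

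We deal with this by ordering the homogeneous subgroups according to the dimensions of their layers. We combine Bony's invariance theorem \cite{Bony} with the touching argument of \cite{MP,Vih,ChoMat}. This shows that either the support is exactly invariant under the lower layers, or a flat piece of strictly smaller type appears. In the first case we prove an improvement of flatness by a viscosity method, as in the theory of nonlocal minimal surfaces \cite{CRS}. The second case can recur only boundedly many times, and this is enough for \eqref{carleson}.

Section~\ref{sec-prelim} contains the definitions and verifies nondegeneracy in cases (a)--(c). In Section~\ref{sec-tools} we prove the rigidity statement, Proposition~\ref{rigid}. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{sec-main}. Unless otherwise indicated, constants, including those implicit in $\lesssim$, may depend on $\G$, $N$, $m$ and the regularity constant.

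\section{Preliminaries}\label{sec-prelim}

\subsection{Carnot groups}
We identify $\G$ with its stratified Lie algebra $V_1\oplus\dots\oplus V_s$ through the exponential map; see \cite{FS}. Fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal. Then $p^{-1}=-p$, the dilations are $\delta_rp=\sum_jr^jp_j$, and
\begin{equation}\label{bch}
(pq)_j=p_j+q_j+\mathsf B_j(p,q).
\end{equation}
Here $\mathsf B_j$ is a linear combination of iterated brackets of components of degree less than $j$, each involving both $p$ and $q$. Let $d$ be the Carnot--Carath\'eodory metric, let $B(x,r)$ denote its closed balls, and put $\|p\|=d(0,p)\approx\max_j|p_j|^{1/j}$.

A \emph{gauge} is an even function $N:\G\setminus\{0\}\to(0,\infty)$ that satisfies $N(\delta_rp)=rN(p)$ and is locally H\"older continuous for $|\cdot|$, with some exponent $\kappa\in(0,1]$. Every left-invariant homogeneous metric gives a gauge.

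A \emph{homogeneous subgroup} is a subalgebra $H=H_1\oplus\dots\oplus H_s$ with $H_j\subset V_j$. Its Haar measures are the multiples of Lebesgue measure, and its homogeneous dimension is $\sum_jj\dim H_j$. Its \emph{type} is $\tau=(\dim H_1,\dots,\dim H_s)$. We order types lexicographically.

Let $L$ be a homogeneous subgroup. Solving \eqref{bch} layer by layer, we can write every $p\in\G$ uniquely as $p=w_L(p)\,l$ with $w_L(p)\in L^\perp$ and $l\in L$. The map $w_L$ is polynomial, commutes with dilations, and depends continuously on $L$. A set or function is \emph{$L$-invariant} if it is invariant under \emph{right} multiplication by $L$. For example, $w_L$ is $L$-invariant.

\begin{definition}
Homogeneous subgroups $L\subset G$ form an \emph{$i$-pair} $(G,L)$ if $L_j=G_j$ for all $j<i$. A linear functional $\ell$ on $V_i$ is then called \emph{admissible} if it vanishes on $L_i$. We write $\ell(p)=\ell(p_i)$ for $p\in\G$.
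\end{definition}

An admissible functional is a homomorphism on $G$, because $\mathsf B_i(p,q)\in L_i$ for $p,q\in G$. If $q\in G$, then $w=w_L(q)$ lies in $G\cap L^\perp$, so $w_j=0$ for $j<i$. Hence, for $\|q\|\le1$,
\begin{equation}\label{split}
q_i-w_i\in L_i,\qquad |w|\lesssim\|q\|^i,\qquad|w-w_i|\lesssim\|q\|^{i+1}.
\end{equation}
Let $f$ be smooth and $L$-invariant. Then $D_xf(v)=\frac{d}{dt}f(x(tv))|_{t=0}$, for $v\in V_i$, defines an admissible functional. (If $f$ is defined only on $G$, we extend $D_xf$ by zero on the orthogonal complement of $G_i$.) Since $f(xq)=f(xw)$ and $2i\ge i+1$, Taylor's formula and \eqref{split} give
\begin{equation}\label{taylor}
|f(xq)-f(x)-D_xf(q)|\le C\|q\|^{i+1},\qquad q\in G,\ \|q\|\le1,
\end{equation}
where $C$ is controlled by the $C^2$ norm of $f(x\,\cdot)$ on a fixed ball.

We write $G^{(i)}$ for the homogeneous subgroup generated by $G_1,\dots,G_{i-1}$. Then $(G,G^{(i)})$ is an $i$-pair, $G^{(1)}=\{0\}$ and $G^{(s+1)}=G$.

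\subsection{Regular measures}
A Radon measure $\mu$ with support $E$, $\diam E>0$, is \emph{$m$-regular} if
$$
C_0^{-1}r^m\le\mu(B(x,r))\le C_0r^m,\qquad x\in E,\ 0<r\le\diam E.
$$
Fix $m$ and $C_0$. Let $\cA$ be the set of such measures with $0\in E$ and $\diam E\ge1$. It is compact for weak convergence, and we fix a metric $\dist$ on $\cA$ that induces this topology. When measures converge in $\cA$, their supports converge locally in the Hausdorff sense. The flat measures of type $\tau$ in $\cA$ form a compact set $\cF_\tau$. A \emph{tangent measure} of $\mu$ at $x$ is a limit of $\mu_{x,r_n}$ with $r_n\to0$.

We use the dyadic cubes of $E$; see \cite{Chr}. Each cube $Q$ has a size $r_Q\in2^{\mathbb Z}$ with $r_Q\le\diam E$, and a center $x_Q\in E$ with $E\cap B(x_Q,cr_Q)\subset Q\subset B(x_Q,Cr_Q)$. The cubes of each size partition $E$, and these partitions are nested. A family of cubes is \emph{Carleson} if, for each cube $Q_0$, the measures of its members contained in $Q_0$ add up to at most $C\mu(Q_0)$.

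\subsection{Singular integral operators}
The kernel $K$ is odd and homogeneous of degree $-m$. It satisfies
\begin{equation}\label{cz}
|K(x^{-1}y)|\lesssim\frac1{d(x,y)^m},\qquad|K(x^{-1}y)-K(z^{-1}y)|\lesssim\frac{d(x,z)^\kappa}{d(x,y)^{m+\kappa}}
\end{equation}
for $d(x,z)\le d(x,y)/2$. We say that $R_\mu$ is \emph{bounded on $L^2(\mu)$} if its truncations to $d(x,y)>t$ are bounded uniformly in $t>0$.

Fix a nonincreasing Lipschitz function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set $\chi_r(p)=\chi(\|p\|/r)$ and $K^r=(1-\chi_r)K$. For $\nu\in\cA$, let $\psi=\chi_1/\int\chi_1\,d\nu$ and define
\begin{align*}
\Lambda(\nu)={}&\frac12\iint(\chi_1K)(x^{-1}y)\,(\psi(x)-\psi(y))\,d\nu(x)\,d\nu(y)\\
&+\iint[K^1(x^{-1}y)-K^1(y)]\,\psi(x)\,d\nu(x)\,d\nu(y).
\end{align*}
By \eqref{cz}, these integrals converge absolutely, and uniformly in $\nu$, near the diagonal and at infinity. So $\Lambda$ is continuous and bounded on $\cA$. If $\nu$ is supported in a homogeneous subgroup $H$, then $\Lambda(\nu)\in H$.

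For an $m$-regular $\mu$, a point $x\in E$ and $0<r\le\diam E$, put
\begin{equation}\label{mean}
M_\mu(x,r)=\Lambda(\mu_{x,r})+\int[K^r(x^{-1}y)-K^1(y)]\,d\mu(y).
\end{equation}
This is an average of $R_\mu1$ over $B(x,r)$. Indeed, let $\psi_{x,r}$ be the multiple of $\chi_r(x^{-1}\cdot)$ with $\mu$-integral one, and let $b_t(z)=\int[K^t(z^{-1}y)-K^1(y)]\,d\mu(y)$. Since $K$ is odd,
\begin{equation}\label{mean2}
M_\mu(x,r)=\lim_{t\to0}\int b_t\,\psi_{x,r}\,d\mu .
\end{equation}
The differences $M_\mu(x,r)-M_\mu(x',r')$ are unchanged when the whole configuration is translated and dilated. For a flat measure $b_t=0$ on the support, so $\Lambda$ vanishes on flat measures.

\begin{definition}
A measure $\nu\in\cA$ is \emph{reflectionless} if its support is unbounded and $M_\nu$ is constant.

Let $0<\sigma\le1$. A pair $(x',r')$ is \emph{$\sigma$-near} $(x,r)$ if $x'\in E\cap B(x,r/\sigma)$ and $\sigma r\le r'\le r/\sigma$. The pair $(x,r)$ is \emph{$\sigma$-quiet} if $r\le\sigma\diam E$ and $|M_\mu(x',r')-M_\mu(x,r)|\le\sigma$ for all $\sigma$-near pairs. A cube $Q$ is \emph{$\sigma$-noisy} if $(x,r_Q)$ fails to be $\sigma$-quiet for some $x\in Q$.
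\end{definition}

By continuity, any limit of measures $(\mu_n)_{x_n,r_n}$ is reflectionless if $(x_n,r_n)$ is $\sigma_n$-quiet for $\mu_n$ and $\sigma_n\to0$. Limits of reflectionless measures are also reflectionless.

\begin{lemma}\label{noise}
If $R_\mu$ is bounded on $L^2(\mu)$, then for each $\sigma$ the $\sigma$-noisy cubes form a Carleson family.
\end{lemma}

\begin{proof}
Here constants may also depend on $\sigma$ and on the norm of $R_\mu$. We may ignore the boundedly many generations with $r_Q>\sigma\diam E$. For every other noisy cube choose two pairs witnessing the failure, and put $g_Q=r_Q^{m/2}(\psi_{x',r'}-\psi_{x,r_Q})$. This function has mean zero, is supported in $B(x_Q,Cr_Q)$, and satisfies $\|g_Q\|_\infty+r_Q\operatorname{Lip}(g_Q)\lesssim r_Q^{-m/2}$. Thus $|\langle g_P,g_Q\rangle|\lesssim(r_P/r_Q)^{1+m/2}$ when $r_P\le r_Q$, and Schur's test gives $\sum_Q|\langle f,g_Q\rangle|^2\lesssim\|f\|^2_{L^2(\mu)}$.

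By \eqref{cz} and the $L^2$ bound, the functions $b_t$ are uniformly bounded in $\mathrm{BMO}(\mu)$. Hence $\sum_{Q\subset Q_0}|\langle b_t,g_Q\rangle|^2\lesssim\mu(Q_0)$. By \eqref{mean2}, each term has a limit of at least $\sigma^2r_Q^m$ as $t\to0$.
\end{proof}

Let $H$ be a homogeneous subgroup of homogeneous dimension $m$. The odd kernel $K|_H$ defines a Calder\'on--Zygmund operator $R_H$ on $L^2(H)$. On $L^\infty(H)$ it acts by
$$
R_H\rho(x)=\lim_{t\to0}\int_H[K^t(x^{-1}y)-K^1(y)]\,\rho(y)\,dy,
$$
with convergence in $L^2_{\rm loc}(H)$.

\begin{definition}\label{nondeg}
The gauge $N$ is \emph{nondegenerate} in dimension $m$ if, for every such $H$, the only functions $\rho\in L^\infty(H)$ with $R_H\rho$ constant are the constants.
\end{definition}

\subsubsection{Examples}
We check that the gauges in Theorem~\ref{main} are nondegenerate. If $\eta$ is a Schwartz function on $H$ with mean zero, then $\eta*K(y)=\mathrm{p.v.}\int_H\eta(z)K(z^{-1}y)\,dz$ is integrable and has mean zero. If $R_H\rho$ is constant, then
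\begin{equation}\label{ann}
\int_H\rho(xy)\,(\eta*K)(y)\,dy=0\qquad\text{for all }x\in H\text{ and all such }\eta.
\end{equation}

\begin{example}\label{ex1}
Suppose that $H$ lies in a single layer $V_j$. This is always so when $m\le2$ or $\G=\R^n$. Then $H$ is abelian, $K|_H$ has Euclidean homogeneity $-\dim H$, and
$$
i\,\xi\cdot\widehat K(\xi)=c\int_{|\omega|=1}|\xi\cdot\omega|\,N(\omega)^{-m-j}\,d\omega>0,\qquad\xi\ne0.
$$
By \eqref{ann} and Wiener's Tauberian theorem, $\widehat\rho$ is supported at the origin. Being bounded, $\rho$ is constant.
\end{example}

\begin{example}\label{ex2}
Let $\He^n=\mathbb C^n\times\R$, with product $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\overline{z'})$ and $N(z,t)=(|z|^4+t^2)^{1/4}$. By Example~\ref{ex1} we may assume that $H=W\times\R$ with $\dim W=m-2\ge1$. Choose orthonormal coordinates $z=(\zeta,v)\in\mathbb C^a\times\R^b$ on $W$ such that $\operatorname{Im}z\cdot\overline{z'}=\sum_jc_j\operatorname{Im}\zeta_j\overline{\zeta_j'}$, where $0<c_j\le1$. For $\lambda\ne0$, $\xi\in\R^b$ and a multi-index $\beta$, let
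$$
\phi_{\beta,\lambda,\xi}(z,t)=e^{i\lambda t+i\xi\cdot v}\prod_{j=1}^a\mathsf L_{\beta_j}(2c_j|\lambda||\zeta_j|^2)\,e^{-c_j|\lambda||\zeta_j|^2},
$$
where the $\mathsf L_k$ are the Laguerre polynomials. These are spherical functions: if $F$ is radial in each $\zeta_j$, then $\phi*F=\big(\int F\overline\phi\big)\phi$; see \cite{HR,Tha}.

The last component $K_2$ of $K$ is a nonzero multiple of $\partial_tN^{2-m}$. Put $\gamma=(m-2)/4$. We write $N^{2-m}=(|z|^2+it)^{-\gamma}(|z|^2-it)^{-\gamma}$ and express both factors as Gamma integrals. The Fourier transform of $N^{2-m}$ in $t$ is then
$$
c\int_0^\infty(u^2+u|\lambda|)^{\gamma-1}e^{-A|z|^2}\,du,\qquad A=2u+|\lambda| .
$$
Since $\int_0^\infty e^{-(A+c)r}\mathsf L_k(2cr)\,dr=(A-c)^k(A+c)^{-k-1}$, the eigenvalue of $K_2$ on $\phi_{\beta,\lambda,\xi}$ is
$$
e_\beta(\lambda,\xi)=c'\lambda\int_0^\infty(u^2+u|\lambda|)^{\gamma-1}A^{-b/2}e^{-|\xi|^2/4A}\prod_{j=1}^a\frac{(A-c_j|\lambda|)^{\beta_j}}{(A+c_j|\lambda|)^{\beta_j+1}}\,du,
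$$
with $c'\ne0$. The integrand is positive because $c_j\le1$. So $e_\beta$ is smooth and has no zeros on $\{\lambda\ne0\}$.

For $h\in C_c^\infty(\{\lambda\ne0\})$, the function $\eta_{\beta,h}=\iint h\,\phi_{\beta,\lambda,\xi}\,d\lambda\,d\xi$ is Schwartz with mean zero, and $\eta_{\beta,h}=\eta_{\beta,h/e_\beta}*K_2$. By \eqref{ann}, all left translates of $\rho$ annihilate every $\eta_{\beta,h}$. They therefore annihilate
$$
\iint h(\lambda,\xi)\exp\Big(i\lambda t+i\xi\cdot v-S|\lambda|\sum_jc_j|\zeta_j|^2\Big)\,d\lambda\,d\xi,\qquad\operatorname{Re}S>0.
$$
Indeed, this is a holomorphic $L^1$-valued function of $S$, and its derivatives at $S=1$ are finite linear combinations of the $\eta_{\beta,h}$.

Multiplying by $S^a$ and letting $S\to+\infty$, we find that the Fourier transform of $\rho$ in $(t,v)$ is supported in $\{\lambda=0\}$. So $\rho$ does not depend on $t$. Finally, $\int K_1(z,t)\,dt=c\,z|z|^{1-m}$ is the Riesz kernel of $W$, and $\rho$ is constant as in Example~\ref{ex1}.
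\end{example}

\begin{example}\label{ex3}
On any Carnot group, define a smooth gauge by
\begin{equation}\label{gauge}
\frac1{N_\lambda(p)}=\int_0^\infty\exp\Big(-\sum_{j=1}^s\lambda^{2j-2}r^{2j}|p_j|^2\Big)\,dr .
\end{equation}
We show that for small $\lambda$ it is nondegenerate in all dimensions. Otherwise there are $\lambda_n\to0$, subgroups $H^n$ of a fixed type, and nonconstant bounded functions $\rho_n$ satisfying \eqref{ann}.

The change of variables $p_j\mapsto\lambda_n^{j-1}p_j$ multiplies the Lie bracket by $\lambda_n$ and turns $N_{\lambda_n}$ into $N_1$. After applying an isometry in each layer, we may work on a fixed graded Euclidean space $Z$, with the fixed kernel $K$ of $N_1$, and with group laws $\cdot_n$ that converge to addition.

The Euclidean Fourier transform $\widehat K$ is smooth on $Z\setminus\{0\}$, and it has no zeros there. Indeed, $m+j$ is an integer, so $N_1^{-m-j}$ is a positive mixture of Gaussians $\Gamma(p)=\exp(-\sum_lc_l|p_l|^2)$. Each of these satisfies
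$$
i\xi_j\cdot\widehat{p_j\Gamma}(\xi)=\frac{|\xi_j|^2}{2c_j}\,\widehat\Gamma(\xi)>0\qquad\text{if }\xi_j\ne0 .
$$

Let $D$ be the Euclidean unit ball of $Z$, and let $D'=D\setminus\delta_{1/4}D$. An \emph{atom} is a function with mean zero, support in $D$ and $C^1$ norm at most one. After translating, dilating and normalizing $\rho_n$, we may assume that
$$
\Big|\int\rho_n(x\cdot_n\delta_ry)\,a(y)\,dy\Big|\le1\quad\text{for all }x,\ r\text{ and atoms }a,
$$
and that $\int\rho_na_n\ge1/2$ for some atom $a_n$. For $f$ with mean zero, put
$$
\|f\|_X=\|f\|_{C^1(D)}+\sup_{R\ge1}R^{m+1/2}\|f\circ\delta_R\|_{C^1(D')} .
$$
Cutting $f$ along dyadic annuli and correcting the means, we can write $f=\sum_{j\ge0}t_j2^{-jm}\tilde a_j\circ\delta_{2^{-j}}$ with atoms $\tilde a_j$ and $|t_j|\lesssim2^{-j/2}\|f\|_X$. Hence $|\int\rho_nf|\le C_1\|f\|_X$, uniformly in $n$.

Next we smooth $a_n$. Let $\Phi$ be a smooth probability density supported in $D$, and set
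$$
c_n(x)=\int a_n(x\cdot_n\delta_ry)\Phi(y)\,dy,\qquad f_n(z)=r^{-m}\int c_n(x)\,\Phi(\delta_{1/r}(x^{-1}\cdot_nz))\,dx .
$$
Then
$$
\int\rho_n(a_n-f_n)=\iint\rho_n(x\cdot_n\delta_ry)\,[a_n(x\cdot_n\delta_ry)-c_n(x)]\,\Phi(y)\,dy\,dx=O(r).
$$
Indeed, the factor multiplying $\rho_n$ is $O(r)$ times an atom in $y$, and it vanishes for $x$ outside a bounded set. Fix $r$ so that $\int\rho_nf_n\ge1/4$. The $f_n$ have mean zero and are bounded in $C_c^\infty$, so a subsequence converges in $X$ to some $f\in C_c^\infty$.

Removing the very low and very high frequencies of $f$, we find $g$ with $\widehat g\in C_c^\infty(Z\setminus\{0\})$ and $\|f-g\|_X<1/(8C_1)$. Since $\widehat K$ has no zeros, $g=\sum_l\eta_l*K_{(l)}$. Here the $K_{(l)}$ are the scalar components of $K$, the $\eta_l$ are Schwartz with mean zero, and the convolution is Euclidean.

Let $g_n$ be the same sum formed with the convolution of $\cdot_n$. Then $g_n\to g$ in $C^1_{\rm loc}$. Also $\|g_n\circ\delta_R\|_{C^1(D')}\le CR^{-m-1}$ uniformly in $n$, because $\int\eta_l=0$. Thus $g_n\to g$ in $X$. But $\int\rho_ng_n=0$ by \eqref{ann}, which contradicts $\int\rho_nf_n\ge1/4$.
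\end{example}

\section{Tools for the proof of Theorem~\ref{main}}\label{sec-tools}

This section is devoted to reflectionless measures. We say that such a measure $\nu$, with support $E$, is \emph{adapted} to an $i$-pair $(G,L)$ if $E\subset G$ and $E$ is $L$-invariant. Let $\cW(\nu)$ be the closure of $\{\nu_{x,r}:x\in E,\ 0<r\le1\}$ in $\cA$. Its elements are reflectionless, and $\cW(\nu')\subset\cW(\nu)$ for all $\nu'\in\cW(\nu)$.

The first lemma gives a pointwise equation at the points where the support is touched from one side.

\begin{lemma}\label{contact}
Let $\nu$ be adapted to an $i$-pair $(G,L)$, let $\ell$ be admissible, and let $x\in E$. Suppose that $\ell(x^{-1}y)\le Cd(x,y)^{i+1}$ for all $y\in E$ near $x$. Then every tangent measure of $\nu$ at $x$ is supported in the homogeneous subgroup $G\cap\ker\ell$. Moreover, for all $r>0$,
\begin{equation}\label{pointwise}
\ell(\Lambda(\nu_{x,r}))=\int\chi_r(x^{-1}y)\,\frac{\ell(x^{-1}y)}{N(x^{-1}y)^{m+i}}\,d\nu(y),
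\end{equation}
and the integral converges absolutely.
\end{lemma}

\begin{proof}
Since $M_\nu(x,t)=M_\nu(x,r)$,
\begin{equation}\label{annulus}
\int((\chi_r-\chi_t)K)(x^{-1}y)\,d\nu(y)=\Lambda(\nu_{x,r})-\Lambda(\nu_{x,t}),
\end{equation}
which stays bounded as $t\to0$. Near $x$, the positive part of $\ell(K(x^{-1}y))$ is $O(d(x,y)^{1-m})$, so it is integrable. By monotone convergence, the negative part is integrable near $x$ as well.

By scale invariance, $|\ell\circ K|$ then has integral zero with respect to every tangent measure at $x$. This proves the first assertion. It follows that $\ell(\Lambda(\nu_{x,t}))\to0$ as $t\to0$, and \eqref{annulus} gives \eqref{pointwise}.
\end{proof}

We will use Bony's theorem \cite[Th\'eor\`eme 2.1]{Bony} in the following form. Let $E$ be a closed subset of a Euclidean space and let $X$ be a smooth vector field. Suppose that $X(x)\perp(z-x)$ whenever $x$ is a nearest point of $E$ to some $z\notin E$. Then the flow of $X$ preserves $E$.

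\begin{lemma}\label{dichotomy}
Let $\nu$ be adapted to the $i$-pair $(G,G^{(i)})$. Then either $E$ is $G^{(i+1)}$-invariant, or some element of $\cW(\nu)$ is supported in $G\cap\ker\ell$, where $\ell$ is admissible and does not vanish identically on $G_i$.
\end{lemma}

\begin{proof}
Write $L=G^{(i)}$. If the first alternative fails, there is $v\in G_i$ such that the flow $x\mapsto x(tv)$ does not preserve $E$. By Bony's theorem, some function $f(y)=-|y-z|^2$ attains its maximum over $E$ at a point $x$ where the linear functional $\lambda(q)=\frac d{dt}f(x(tq))|_{t=0}$ satisfies $\lambda(v)\ne0$. Since $xL\subset E$, the functional $\lambda$ vanishes on $L$. So $\ell=\lambda|_{V_i}$ is admissible.

Let $y\in E$ be close to $x$, and put $w=w_L(x^{-1}y)$. Then $xw\in E$, so $\lambda(w)\le C|w|^2$. By \eqref{split},
$$
\ell(x^{-1}y)=\lambda(w_i)\le C'd(x,y)^{i+1}.
$$
Now apply Lemma~\ref{contact}.
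\end{proof}

\begin{lemma}\label{exist}
If a reflectionless measure $\nu$ is supported in a homogeneous subgroup $G$, then $\cW(\nu)$ contains a flat measure supported in $G$.
\end{lemma}

\begin{proof}
We use induction on $\dim G$. Apply Lemma~\ref{dichotomy} for $i=1,\dots,s$ in turn. If the second alternative ever occurs, the induction hypothesis applies. Otherwise $E=G$. Then $G$ has homogeneous dimension $m$, and $\nu$ has a density with respect to Haar measure that is bounded above and below. The tangent measure at a Lebesgue point of this density is flat.
\end{proof}

Next we prove a Liouville theorem for the linearized equation. Let $(H,L)$ be an $i$-pair, where $H$ has homogeneous dimension $m$, and fix a Haar measure on $H$. Put
$$
k=N^{-m-i},\qquad k^r=(1-\chi_r)k,\qquad a_r=\int_Hk^r=a_1r^{-i}.
$$
We consider functions on $H$ that satisfy
\begin{equation}\label{growth}
|U(y)|\le C(1+\|y\|)^\gamma\qquad\text{for some }0\le\gamma<i+\kappa .
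\end{equation}
For these, the integral
$$
I_rU(x)=\int_HU(y)\,[k^r(x^{-1}y)-k^1(y)]\,dy
$$
converges absolutely and is continuous in $x$. For smooth $L$-invariant $U$, let
$$
\cL_rU(x)=\int_H[U(xq)-U(x)-D_xU(q)]\,(\chi_rk)(q)\,dq .
$$
By \eqref{taylor}, this converges absolutely and tends to zero as $r\to0$. Because $k$ is even, $\cL_rU+I_rU-a_rU$ does not depend on $r$. We call a smooth $L$-invariant function $U$ satisfying \eqref{growth} \emph{harmonic} if this expression is constant on $H$. Left translations and dilations preserve harmonicity.

\begin{proposition}\label{liouville}
Every harmonic function is the sum of a constant and an admissible functional.
\end{proposition}

\begin{proof}
All balls in this proof are taken in $H$. We begin with a H\"older estimate, following the method of Silvestre \cite{Sil}. Assume \eqref{growth} with $C=1$, and let $\omega(r)$ be the oscillation of $U$ on $B(0,r)$. We claim that
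\begin{equation}\label{holder}
\omega(r)\le C_\gamma r^\theta,\qquad0<r\le2,
\end{equation}
for some $\theta\in(0,1)$ independent of $U$ and $\gamma$.

Choose $A\ge2$ and a smooth function $\eta:H\cap L^\perp\to[0,1]$ that is supported in $B(0,A/2)$ and equals $1$ on $w_L(B(0,1))$. Put $\eta_r=\eta\circ\delta_{1/r}\circ w_L$. By scaling, $|\cL_1\eta_r|\le Cr^{-i}$ on $B(0,Ar)$ for $r\le1$.

Let $M=\max_{B(0,Ar)}U$, and suppose that $\max_{B(0,r)}U+\lambda>M$. Let $x$ maximize $f=U+\lambda\eta_r$ over $L^\perp\cap B(0,Ar)$. Since $f$ is $L$-invariant, $f(x)>M$, and therefore $x\in B(0,Ar/2)$. At each $y\in H$, either $\eta_r(y)=0$ or $f(y)=f(w_L(y))\le f(x)$. Hence $f(y)-f(x)\le(U(y)-M)_+$ on all of $H$. In particular $D_xf=0$, and
\begin{equation}\label{touch}
\cL_1U(x)\le C\lambda r^{-i}+\int_H(f(y)-f(x))\,(\chi_1k)(x^{-1}y)\,dy .
\end{equation}

First take $r=1$ and let $\lambda$ be a large constant. This gives a point of $B(0,A)$ at which $\cL_1U\le C_\gamma$, and the same argument applies to $-U$. By harmonicity and \eqref{growth}, the oscillation of $\cL_1U$ on $B(0,A)$ is at most $C_\gamma$. Thus $|\cL_1U|\le C_\gamma$ on $B(0,A)$.

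Now suppose that $U$ is not constant on $B(0,2)$. Since $U$ is smooth, $\omega(r)r^{-\theta}$ attains its maximum over $(0,2]$ at some $r$. If $Ar>1/4$, then \eqref{holder} follows. Otherwise put $\Omega=\omega(Ar)\le A^\theta\omega(r)$. Replacing $U$ by $-U$ if necessary, we may assume that $U\le M-\Omega/2$ on at least half of $B(0,Ar)$. We have $\max_{B(0,r)}U\ge M-\Omega+\omega(r)$, so we may take $\lambda=2(1-A^{-\theta})\Omega$.

For small $\theta$, we get $f(y)-f(x)\le-\Omega/4$ on that half of the ball. For $Ar<\|y\|\le2$,
$$
f(y)-f(x)\le\omega(\|y\|)-\omega(r)\le\Omega\big((\|y\|/r)^\theta-1\big).
$$
Therefore \eqref{touch} gives
$$
-C_\gamma\le\Omega r^{-i}\Big(C(1-A^{-\theta})-c+C\int_A^\infty(t^\theta-1)\,\frac{dt}{t^{i+1}}\Big).
$$
For small $\theta$ the bracket is at most $-c/2$. Then $\omega(r)\le\Omega\le C_\gamma r^i$, which proves \eqref{holder}.

Applying \eqref{holder} to $R^{-\gamma}U(x\,\delta_R\,\cdot)$, we obtain
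\begin{equation}\label{holder2}
|U(xq)-U(x)|\le CR^{\gamma-\theta}\|q\|^\theta,\qquad R\ge\max\{1,\|x\|,\|q\|\}.
\end{equation}
In particular, bounded harmonic functions are constant. For fixed $g\in H$ we have $\|x^{-1}gx\|\le C_g(1+\|x\|)^{1-1/s}$. So by \eqref{holder2}, $U(g\,\cdot)-U$ is harmonic with growth exponent $\max\{0,\gamma-\theta/s\}$.

Iterating, we find that all left differences of $U$ of some fixed order vanish. The smooth function $U$ is thus a polynomial of bounded degree on every line through $0$, and hence it is a polynomial. Its homogeneous degree is at most $i$, because $\gamma<i+1$. Since $U=U\circ w_L$ and $H\cap L^\perp$ has no layers below the $i$-th, $U(y)$ is an affine function of $w_L(y)_i$. By \eqref{split}, this proves the proposition.
\end{proof}

The following improvement of flatness is the main step of the proof.

\begin{proposition}\label{height}
There is $\ve_0>0$ with the following property. Let $\nu$ be a reflectionless measure such that
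\begin{equation}\label{flatinf}
\dist(\nu_{0,R},\cF_\tau)\le\ve_0\qquad\text{for all }R\ge1 .
\end{equation}
If $\nu$ is adapted to an $i$-pair $(G,L)$, then there is a subspace $W$ with $L_i\subset W\subset V_i$ and $\dim W=\tau_i$ such that $y_i\in W$ for all $y\in\supp\nu$.
\end{proposition}

\begin{proof}
Suppose not. Take counterexamples $\nu_n$, with supports $E_n$ and pairs $(G^n,L^n)$, that satisfy \eqref{flatinf} with constants tending to zero. We may assume that $i$, $\tau$ and the types of $G^n$ and $L^n$ are fixed.

\emph{Step 1: normalization.} For any $R_n\ge1$, a subsequence of $(\nu_n)_{0,R_n}$ converges to a Haar measure of a subgroup $H$ of type $\tau$, while $G^n\to G$ and $L^n\to L$. Since $L^n\subset E_n\subset G^n$, we have $L\subset H\subset G$. So $(H,L)$ is an $i$-pair, and $\dim L_i^n\le\tau_i$. Define
$$
\beta_n(R)=\min_W\ \max_{y\in E_n\cap B(0,R)}\frac{\dist(y_i,W)}{R^i},\qquad b_n=\sup_{R\ge1}\beta_n(R),
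$$
where $W$ ranges over the $\tau_i$-dimensional subspaces of $V_i$ containing $L^n_i$, and the distance is Euclidean. The compactness just described shows that $b_n\to0$. Also $b_n>0$, since otherwise a limit of minimizers as $R\to\infty$ would satisfy the conclusion.

After a dilation, we may assume that $\beta_n(1)\ge b_n/2$ and that $\beta_n(R)\le b_n$ for $R\ge1$. Passing to a subsequence, we assume that $\nu_n$ converges to a Haar measure $dy$ on $H$ and that $L^n\to L$.

By the same compactness, for large $n$ and all $R\ge1$, the set $\{R^{-i}y_i:y\in E_n\cap B(0,R)\}$ contains $\tau_i$ vectors whose Gram determinant is bounded below. Hence minimizers at scales $R$ and $2R$ make an angle $O(b_n)$. Let $W_n$ be a minimizer at scale $1$, and let $P_n$ be the orthogonal projection of $V_i$ onto $W_n^\perp$. Then $\mathbf u_n(y)=b_n^{-1}P_ny_i$ satisfies
\begin{equation}\label{ugrowth}
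|\mathbf u_n(y)|\lesssim(1+\|y\|)^i\log(2+\|y\|),\qquad y\in E_n .
\end{equation}

Let $u_n$ be one coordinate of $\mathbf u_n$ in a fixed basis. It is an admissible functional for $(G^n,L^n)$. Let $c_n$ be its value on the constant vector $M_{\nu_n}$. Along a subsequence, $c_n\to c\in[-\infty,\infty]$, the measures $u_n\nu_n$ converge weakly to $u\,dy$, and the graphs of $u_n|_{E_n}$ converge locally in the Hausdorff sense to a closed subset of $H\times\R$.

Let $\ou(x)$ and $\uu(x)$ be the largest and smallest heights of this set above $x\in H$. These functions are $L$-invariant, and they are upper and lower semicontinuous respectively. Moreover $\uu\le u\le\ou$ almost everywhere, and all three functions satisfy the bound in \eqref{ugrowth}.

\emph{Step 2: an inequality at contact points.} Call $x\in H$ an \emph{upper contact point} if, for some vector $a$ and some $C$,
$$
\ou(xq)\le\ou(x)+\langle a,q\rangle+C|q|^2\qquad\text{for all small }q\in H .
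$$
We claim that at every such point
\begin{equation}\label{visc}
I_ru(x)-a_r\ou(x)\ge c-C'r\qquad\text{for all small }r>0 .
\end{equation}

Choose $x_n'\in E_n$ with $x_n'\to x$ and $u_n(x_n')\to\ou(x)$. Put
$$
\phi_n(y)=\langle a,w\rangle+(C+1)|w|^2,\qquad w=w_{L^n}\big((x_n')^{-1}y\big).
$$
For a small fixed $r_0>0$, let $x_n$ maximize $u_n-\phi_n$ over the points of $E_n$ of the form $x_n'w$ with $w\in(L^n)^\perp$ and $|w|\le r_0$. The contact inequality forces $x_n\to x$ and $u_n(x_n)\to\ou(x)$.

Now $E_n$, $u_n|_{E_n}$ and $\phi_n$ are all $L^n$-invariant. So for large $n$ the point $x_n$ also maximizes $u_n-\phi_n$ over $E_n\cap B(x_n,r_1)$, where $r_1>0$ does not depend on $n$. By \eqref{taylor}, the admissible functional $\ell_n=u_n-D_{x_n}\phi_n$ satisfies $\ell_n(x_n^{-1}y)\le C''d(x_n,y)^{i+1}$ on that set, uniformly in $n$. Then \eqref{pointwise} gives
$$
\ell_n\big(\Lambda((\nu_n)_{x_n,r})\big)\le C'r,\qquad r\le r_1 .
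$$

Fix such an $r$. The measures $(\nu_n)_{x_n,r}$ converge to a flat measure, so $\Lambda((\nu_n)_{x_n,r})\to0$. The functionals $D_{x_n}\phi_n$ are bounded, so replacing $\ell_n$ by $u_n$ costs only $o(1)$. By \eqref{mean},
$$
c_n-\int\big[(u_n(y)-u_n(x_n))\,k^r(x_n^{-1}y)-u_n(y)\,k^1(y)\big]\,d\nu_n(y)\le C'r+o(1).
$$
The tails of these integrals are uniformly small by \eqref{ugrowth}. Letting $n\to\infty$ proves \eqref{visc}.

Replacing $u_n$ by $-u_n$ gives the reverse inequality for $\uu$ at lower contact points. Contact points of both kinds exist, as one sees by maximizing $\ou(y)-C|y|^2$ or $-\uu(y)-C|y|^2$ over a ball, with $C$ large. Hence $c$ is finite.

\emph{Step 3: the limit is affine.} We use a sup-convolution, as in \cite{CIL}, formed with left translations:
$$
v(x)=v_\sigma(x)=\max_{g\in H,\ |g|\le1}\big[\ou(gx)-|g|^2/\sigma\big].
$$
These functions are $L$-invariant, and they decrease to $\ou$ as $\sigma\to0$. For $x$ in a given bounded set, a maximizer $g_x$ is $O(\sqrt\sigma)$. For small $\sigma$, the function $v$ is therefore touched from below at $x$ by the smooth function $y\mapsto\ou(g_xx)-|g_xxy^{-1}|^2/\sigma$. So $v$ is semiconvex on that set, and by Alexandrov's theorem it is twice differentiable almost everywhere.

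Let $x$ be a point of twice differentiability, and put $x'=g_xx$. Then $\ou(x')\ge\ou(x)$, and $\ou(x'q)-\ou(x')\le v(xq)-v(x)$ for all $q\in H$. Thus $x'$ is an upper contact point. For $t<r\le1$,
\begin{align*}
I_tu(x')-a_t\ou(x')&=I_ru(x')-a_r\ou(x')+\int_H(u(x'q)-\ou(x'))\,((\chi_r-\chi_t)k)(q)\,dq\\
&\le I_ru(x')-a_r\ou(x)+\int_H(v(xq)-v(x))\,((\chi_r-\chi_t)k)(q)\,dq .
\end{align*}
Let $t\to0$, and use \eqref{visc} and the continuity of $I_ru$. For almost every $x$ we obtain
$$
\cL_rv(x)+I_ru(x)-a_r\ou(x)\ge c-o(1),
$$
where, for fixed $r$, the error tends to zero locally uniformly as $\sigma\to0$.

Let $\varphi\in C_c^\infty(H)$ be a probability density, and write $Sf(x)=\int\varphi(g)f(gx)\,dg$. By semiconvexity and \eqref{split}, the integrand of $\cL_rv$ is at least $-C_\sigma\|q\|^{1-m}$. So $S\cL_rv=\cL_rSv$ by Tonelli's theorem. Since $Sv_\sigma\to S\ou$ in $C^2_{\rm loc}$, we get the first of the inequalities
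\begin{equation}\label{two}
\cL_rS\ou+SI_ru-a_rS\ou\ \ge\ c\ \ge\ \cL_rS\uu+SI_ru-a_rS\uu .
\end{equation}
The second follows by symmetry.

Subtracting gives $a_rS(\ou-\uu)\le\cL_rS(\ou-\uu)$. As $r\to0$ we have $a_r\to\infty$, while the right side tends to zero. So $\ou=\uu=u$ almost everywhere, and equality holds in \eqref{two}. The difference $SI_ru-I_rSu$ is constant, so $Su$ is harmonic. Since $\varphi$ is arbitrary, Proposition~\ref{liouville} shows that $u$ agrees almost everywhere with the sum of a constant and an admissible functional. From now on we use this representative of $u$.

\emph{Step 4: conclusion.} Suppose that $\ou(x_0)>u(x_0)$ for some $x_0$. Maximizing $\ou(y)-u(y)-C|y-x_0|^2$ near $x_0$, with $C$ large, gives an upper contact point $x$ with $\ou(x)>u(x)$. The quantity $I_ru(x)-a_ru(x)$ does not depend on $r$. So the left side of \eqref{visc} tends to $-\infty$ as $r\to0$, which is impossible. Thus $\ou\le u$ everywhere, and similarly $\uu\ge u$. The limit of the graphs is therefore the graph of $u$, and in particular $u(0)=0$.

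We apply this to every coordinate. There is then a linear map $T:V_i\to V_i$, vanishing on $L_i$, such that $\mathbf u_n(y)-Ty_i\to0$ uniformly on $E_n\cap B(0,1)$. Choose linear maps $T_n\to T$ that vanish on $L^n_i$. The subspace $\widetilde W_n=(\mathrm{Id}-b_nT_n)^{-1}W_n$ has dimension $\tau_i$ and contains $L_i^n$. For $y\in E_n\cap B(0,1)$,
$$
\dist(y_i,\widetilde W_n)\le2|P_n(y_i-b_nT_ny_i)|\le2b_n|\mathbf u_n(y)-T_ny_i|=o(b_n).
$$
This contradicts $\beta_n(1)\ge b_n/2$.
\end{proof}

\begin{proposition}\label{rigid}
Let $N$ be nondegenerate in dimension $m$, and let $\nu$ be a reflectionless measure satisfying \eqref{flatinf}. Then either $\nu\in\cF_\tau$, or $\cW(\nu)$ contains a flat measure of type smaller than $\tau$.
\end{proposition}

\begin{proof}
Assume that the second alternative fails. Let $G$ be the smallest homogeneous subgroup containing $E=\supp\nu$. We show by induction on $i$ that $E$ is $G^{(i)}$-invariant and that $\dim G_j\le\tau_j$ for $j<i$. This is trivial for $i=1$.

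Suppose it holds for some $i\le s$. Proposition~\ref{height} places $E$ in the homogeneous subgroup $\{p\in G:p_i\in W\}$. By the minimality of $G$, we get $\dim G_i\le\tau_i$. If $E$ were not $G^{(i+1)}$-invariant, Lemmas~\ref{dichotomy} and~\ref{exist} would give a flat measure in $\cW(\nu)$ whose support $H$ satisfies $H\subset G$ and $H_i\ne G_i$. Its type would be smaller than $\tau$, contrary to our assumption. This completes the induction.

It follows that $E=G$. So $G$ has homogeneous dimension $m=\sum_jj\tau_j$, and hence it has type $\tau$. Write $d\nu=\rho\,dy$, with $\rho$ bounded above and below. By \eqref{mean2}, the averages $\int R_G\rho\ \psi_{x,r}\,d\nu$ do not depend on $(x,r)$. Lebesgue's differentiation theorem shows that $R_G\rho$ is constant. By nondegeneracy, $\rho$ is constant.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec-main}

Let $\mu$ be $m$-regular with support $E$, and let $R_\mu$ be bounded. By Lemma~\ref{noise}, there are $\sigma$-quiet pairs for every $\sigma$. So a reflectionless measure exists, and by Lemma~\ref{exist} a flat measure exists. In particular, $m$ is an integer.

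From now on we assume that $N$ is nondegenerate in dimension $m$. By Examples~\ref{ex1}--\ref{ex3}, this covers cases (a)--(c). Put
$$
\sd_\tau(x,r)=\dist(\mu_{x,r},\cF_\tau),\qquad\sd(x,r)=\min_\tau\sd_\tau(x,r),
$$
where $\tau$ runs over the finitely many types with $\cF_\tau\ne\emptyset$. A flat measure $\nu$ satisfies $\nu_{x,r}=\nu$ for all $x\in\supp\nu$ and $r>0$. Compactness therefore gives the following fact.
\begin{itemize}
\item[$(*)$] For all $\ve>0$ and $\sigma\in(0,1]$ there is $\ve'>0$ such that, if $\sd_\tau(x,r)\le\ve'$, then $r\le\sigma\diam E$ and $\sd_\tau(x',r')\le\ve$ for all pairs $(x',r')$ that are $\sigma$-near $(x,r)$.
\end{itemize}
Fix $\ve>0$, and let $\ve_1\le\min\{\ve,\ve_0\}$ be given by $(*)$ with $\sigma=1$. Constants below may also depend on $\ve$.

\begin{lemma}\label{step}
For every $\eta>0$ there is $\sigma>0$ such that each $\sigma$-quiet pair $(x,r)$ has the following properties.
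\begin{enumerate}
\item There is a $\sigma$-near pair $(x',r')$ with $r'\le r$ and $\sd(x',r')<\eta$.
\item Suppose that $\sd_\tau(x,R)\le\ve_1$ for $r\le R\le r/\sigma$. Then either the same inequality holds for $r/2\le R\le r$, or the pair in (1) can be chosen with $\sd_{\tau'}(x',r')<\eta$ for some $\tau'<\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\sigma\to0$ and rescale them so that $(x,r)=(0,1)$. A subsequence converges to a reflectionless measure $\nu$.

If $\cW(\nu)$ meets $\cF_{\tau'}$, then $\dist(\nu_{z,t},\cF_{\tau'})<\eta$ for some $z\in\supp\nu$ and $t\le1$. This inequality passes to the approximating measures at points close to $z$. Hence (1) follows from Lemma~\ref{exist}.

In (2), the measure $\nu$ satisfies \eqref{flatinf}, so Proposition~\ref{rigid} applies. If $\nu\in\cF_\tau$, then $\sd_\tau(0,R)\to0$ uniformly for $1/2\le R\le1$. Otherwise the preceding observation applies with some $\tau'<\tau$.
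\end{proof}

We now count the non-flat scales that a point meets before its first non-quiet scale. Let $n_\sigma(y,r)$ be the number of $t\in2^{\mathbb Z}\cap(0,r]$ such that $\sd(y,t)>\ve$ and $(y,t')$ is $\sigma$-quiet for all $t'\in2^{\mathbb Z}\cap[t,r]$. Call $(x,r)$ \emph{$\sigma$-good} if
$$
\mu\big(\{y\in E\cap B(x,r/\sigma):n_\sigma(y,r)\le1/\sigma\}\big)\ge\sigma r^m .
$$
A $\sigma$-good pair is $\sigma'$-good for all $\sigma'\le\sigma$. For $r'\le r$ we have
$$
n_\sigma(y,r)\le n_\sigma(y,r')+1+\log_2(r/r').
$$
This has the following consequence.
\begin{itemize}
\item[$(**)$] If a $\sigma$-good pair $(x',r')$ with $r'\le r$ is $\sigma$-near $(x,r)$, then $(x,r)$ is $\sigma'$-good, where $\sigma'>0$ depends only on $\sigma$ and $m$.
\end{itemize}

\begin{lemma}\label{good}
For each type $\tau$ there is $\eta_\tau>0$ such that every pair with $\sd_\tau(x,r)<\eta_\tau$ is $\eta_\tau$-good.
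\end{lemma}

\begin{proof}
We use induction on $\tau$. Let $\eta$ be the minimum of $1$ and the numbers $\eta_{\tau'}$ with $\tau'<\tau$. Take $\sigma\le\eta$ from Lemma~\ref{step}. By the induction hypothesis and $(**)$, there is $\sigma'\le\sigma$ such that any pair satisfying the second alternative in Lemma~\ref{step}(2) is $\sigma'$-good.

Suppose that $\sd_\tau(x,r)<\eta_\tau$. If $\eta_\tau$ is small, $(*)$ gives $\sd_\tau(y,R)\le\ve_1$ for all $y\in E\cap B(x,r)$ and $r/2\le R\le r/\sigma$. For each such $y$, let $t(y)$ be the largest $t\in2^{\mathbb Z}\cap(0,r]$ such that $(y,t)$ is either $\sigma'$-good or not $\sigma$-quiet. Put $t(y)=0$ if there is no such $t$. Repeated use of Lemma~\ref{step}(2) gives
\begin{equation}\label{propagate}
\sd_\tau(y,R)\le\ve_1\qquad\text{for all }R>0\text{ with }t(y)\le R\le r .
\end{equation}

Let $Y$ be the set of $y\in E\cap B(x,r)$ for which $t(y)>0$ and $(y,t(y))$ is $\sigma'$-good. At all other points of $E\cap B(x,r)$ we have $n_{\sigma'}(y,r)=0$.

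If $y\in Y$, then the ball $B_y=B(y,t(y)/\sigma')$ contains a set of measure at least $\sigma't(y)^m$ on which $n_{\sigma'}(\cdot,t(y))\le1/\sigma'$. For $z$ in this set, \eqref{propagate} and the choice of $\ve_1$ give $\sd(z,R)\le\ve$ whenever $t(y)/\sigma'\le R\le r$. Hence $n_{\sigma'}(z,r)\le C(\sigma')$.

Consider the set
$$
F=\{z\in E\cap B(x,2r/\sigma'):n_{\sigma'}(z,r)\le C(\sigma')\}.
$$
It contains $(E\cap B(x,r))\setminus Y$, and it contains a fixed proportion of the measure of each ball $B_y$ with $y\in Y$. The $5r$-covering lemma gives $\mu(F)\ge c(\sigma')r^m$. So $(x,r)$ is $\eta_\tau$-good if $\eta_\tau$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{step}(1), Lemma~\ref{good} and $(**)$, there is $\sigma>0$ such that every $\sigma$-quiet pair is $\sigma$-good. Fix this $\sigma$. Call a cube $P$ \emph{bad} if $\sd(y,r_P)>\ve$ for all $y\in P$. We show that the bad cubes form a Carleson family.

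For a cube $Q$, let $\cT(Q)$ consist of the cubes $P\subset Q$ such that no cube between $P$ and $Q$, both included, is $\sigma$-noisy. We claim that there are $J\in\mathbb N$ and $\theta>0$, independent of $Q$, such that
\begin{equation}\label{jn}
\mu\big(\{y\in Q:y\text{ lies in at most }J\text{ bad cubes of }\cT(Q)\}\big)\ge\theta\mu(Q).
\end{equation}

Choose $r\in2^{\mathbb Z}$ with $r\le r_Q$, $r\approx\sigma r_Q$ and $E\cap B(x_Q,r/\sigma)\subset Q$. Any $y\in Q$ lies in at most $n_\sigma(y,r)+\log_2(r_Q/r)$ bad cubes of $\cT(Q)$. If $(x_Q,r)$ is $\sigma$-quiet, then it is $\sigma$-good, and \eqref{jn} follows. Otherwise the cube of size $r$ containing $x_Q$ is noisy, and each of its points lies in at most $\log_2(r_Q/r)$ cubes of $\cT(Q)$. This again gives \eqref{jn}.

By \eqref{jn}, the bad cubes of $\cT(Q)$ that have exactly $J$ strictly larger bad ancestors in $\cT(Q)$ have total measure at most $(1-\theta)\mu(Q)$. Iterating inside these cubes, we obtain
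$$
\sum_{P\in\cT(Q),\ P\text{ bad}}\mu(P)\le\frac{J+1}\theta\,\mu(Q).
$$
Every cube contained in a given cube $Q_0$ is either noisy or belongs to $\cT(Q)$, where $Q$ is $Q_0$ or a child of a noisy cube contained in $Q_0$. By Lemma~\ref{noise}, the bad cubes form a Carleson family.

Finally, let $\ve^*>0$. If $\ve$ is small enough, compactness shows that every cube $P$ that is not bad satisfies $\alpha_\mu(y,r)\le\ve^*$ for all $y\in P$ and $r_P/2\le r\le r_P$. This proves \eqref{carleson} for $\ve^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For each $\ve$, almost every point lies in only finitely many bad cubes. By $(*)$, it follows that $\sd(x,r)\to0$ as $r\to0$ for $\mu$-almost every $x$. This proves (1).

If $m=1$, the flat measures are supported on horizontal lines, which are isometric to $\R$. The Carleson estimate for bad cubes then says that the metric space $E$ satisfies the bilateral weak geometric lemma. By Bate, Hyde and Schul \cite{BHS}, a $1$-regular metric space with this property has big pieces of Lipschitz images of subsets of $\R$. By F\"assler and Violo \cite{FV}, a $1$-regular set with such big pieces in a complete, doubling, quasiconvex space is contained in a closed connected $1$-regular set. This proves (2).

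Part (3) follows from (1) and Merlo's Marstrand--Mattila criterion \cite{Mer}. That criterion applies in codimension one, in any Carnot group, to a Radon measure that almost everywhere has positive lower density, finite upper density and only flat tangent measures. It states that such a measure is carried by countably many intrinsic $C^1$ hypersurfaces.
\end{proof}

\end{document}
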